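# Iterated satellite operators beyond the Blanchfield condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cha and Kim proved that the filtration of the knot concordance group by iterates of a winding number zero pattern has infinite rank graded quotients, provided the axis has nonzero Blanchfield self-pairing. We weaken this hypothesis to one that allows axes arbitrarily deep in the derived series, and we obtain explicit infinite independent families. For patterns whose underlying knot is a torus knot, or a fibered knot with irreducible Alexander polynomial, we prove the topological Hedden–Pinzón-Caicedo conjecture for every axis. When the self-pairing has a pole at a root of unity, we strengthen independence to a linear lower bound on the four-genus. This gives $n$-solvable knots of arbitrarily large topological four-genus for every $n$.

## 1. Introduction

Let $\mathcal C$ be the topological knot concordance group and $g_4$ the topological four-genus. Write $E(K)$ for the exterior of a knot $K$, $M(K)$ for its zero surgery, and $\rho_0(K)$ for the average of its Levine–Tristram signature function.

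All patterns have winding number zero. A pattern $P$ has an underlying knot $P(U)$, where $U$ is the unknot, and an axis $\eta\subset E(P(U))$. We write $B\ell$ for Blanchfield forms.

### Previous results

Hedden and Pinzón-Caicedo [HPC] conjectured that every satellite operator is constant or has image generating a subgroup of infinite rank. They also asked whether, for non-constant $P$, all the groups
$$\operatorname{gr}_n(P)=\langle P^n(\mathcal C)\rangle/\langle P^{n+1}(\mathcal C)\rangle$$
have infinite rank. They worked smoothly, and proved the conjecture under a linking number condition in the double branched cover. The best topological results I know are the following.

* **Graded quotients.** Cha and Kim [CK], extending [CHL11, Cha14], proved that $\operatorname{gr}_n(P)$ has infinite rank if $B\ell(\eta,\eta)\ne0$. They also treat composites of such patterns, and show that $\operatorname{gr}_0(P)$ always has infinite rank. Their general argument produces finite independent families, and they ask for explicit infinite ones.
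* **Deep curves.** Cochran–Teichner [CT] and Cochran–Kim [CoK] detect simultaneous infection along suitably chosen collections of curves deep in the derived series.
* **Rank expansion.** An operator $P$ is rank-expanding [DHMS] if $\{P(aK)\}_{a\in\mathbb Z}$ has infinite rank for some $K$. Livingston [Li] proved this when a lift of $\eta$ generates the nontrivial first homology of the double branched cover. That condition fails for $P^n$ when $n\ge2$.
* **Four-genus.** Cha [Cha08, Remark 5.6] asked whether there are $n$-solvable knots of arbitrarily large four-genus. This was proved for $n=0$ by Gilmer [Gi], for $n=1$ by Cha [Cha08], and for $n=2$ by Cha, Miller and Powell [CMP], who conjectured it for all $n$.

### New results

Definition 2.1 assigns to each pattern a *depth* in $\{1,2,\dots,\infty\}$. The Cha–Kim condition $B\ell(\eta,\eta)\neq0$ implies depth one.

Let $\mathcal D_n\subset\mathcal C$ be generated by the classes $Q(K)-Q(U)$, where $K$ is any knot and $Q$ is any composite of $n$ patterns. Call a sequence of knots $J_1,J_2,\dots$ *$C$-lacunary* if
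$$|\rho_0(J_1)|\ge C\qquad\text{and}\qquad |\rho_0(J_{j+1})|\ge C\,|\rho_0(J_j)|\quad\text{for all } j.$$
For an integer $C$, one example is the sequence in which $J_j$ is the sum of $C^j$ right-handed trefoils.

**Theorem A.** *Let $Q=P_1\circ\dots\circ P_n$, where $n\geq1$ and each $P_k$ has finite depth. There is an explicit $C$ such that, for every $C$-lacunary sequence, the knots $Q(J_1),Q(J_2),\dots$ are linearly independent in $\mathcal C/\mathcal D_{n+1}$.*

*Consequently, if $P$ has finite depth and $n\ge1$, then:*

1. *after deleting at most one term, the knots $P^n(J_j)$ are linearly independent in $\operatorname{gr}_n(P)$;*
2. *for every knot $K$ with $\rho_0(K)\neq0$, the knots $P^n(aK)$, $a\ge1$, generate an infinite rank subgroup of $\operatorname{gr}_n(P)$.*

Call a knot *anisotropic* if $B\ell(x,x)\neq0$ for every nonzero $x$ in its rational Alexander module. This holds when the Alexander polynomial is a product of distinct irreducible symmetric polynomials, since the form is then an orthogonal sum of nonsingular forms on pairwise non-isomorphic simple modules. In particular it holds for torus knots and for knots with irreducible Alexander polynomial.

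**Theorem B.** *Suppose that $R=P(U)$ is a nontrivial fibered knot.*

1. *Suppose $\Delta_R$ is irreducible and is not a polynomial in $t^k$ for any $k\ge2$. If $\eta\ne1$ in $\pi_1M(R)$, then $P$ has finite depth. Hence every $\operatorname{gr}_n(P)$ has infinite rank.*
2. *Suppose $R$ is anisotropic. If $\eta=1$ in $\pi_1E(R)$, then $P$ is constant on $\mathcal C$. Otherwise $\operatorname{gr}_1(P)$, and hence $\langle P(\mathcal C)\rangle$, has infinite rank.*

The constancy statement in (2) follows from [CFT]. The new part is its converse.

For example, let $R=T_{2,5}$. The commutator subgroup of $\pi_1M(R)$ is a genus two surface group, so it is not solvable. Every homotopy class in $E(R)$ contains a curve unknotted in $S^3$. Thus (1) applies to axes arbitrarily deep in the derived series, and such axes vanish in the Alexander module. These patterns are not composites of Cha–Kim patterns either, because $E(R)$ contains no essential torus.

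**Theorem C.** *Suppose that $B\ell(\eta,\eta)\in\mathbb Q(t)/\mathbb Q[t^{\pm1}]$ has a pole at a root of unity. Among the roots of unity, choose $\zeta$ at which the pole order is largest, and let $m$ be the order of $\zeta$. For each $n\ge1$ there is an explicit $C$ such that*
$$g_4\Big(D+\sum_{j=1}^{l}a_jP^n(J_j)\Big)>\frac{|a_l|}{4(2m)^n}$$
*for every $C$-lacunary sequence, every $D\in\mathcal D_{n+1}$, and all integers $a_1,\dots,a_l$ with $a_l\neq0$.*

**Corollary D.** *For every $n$, the group of $n$-solvable knots contains an infinite rank subgroup in which every nonzero element has positive stable four-genus. In particular, there are $n$-solvable knots of arbitrarily large topological four-genus.*

*Proof.* We may assume $n\geq1$. Let $P(U)$ be the square knot, and let $\eta$ generate the Alexander module of one trefoil summand. Theorem C applies with $m=6$. Choose the $J_j$ with Arf invariant zero. Then $P^n(J_j)$ is $n$-solvable by [COT04, Proposition 3.1]. ∎

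All independence statements and genus bounds above also hold smoothly. The Hedden–Pinzón-Caicedo conjecture for arbitrary patterns is not settled here.

The use of Cheeger–Gromov bounds comes from [CT], and induction through Blanchfield forms comes from [CHL09]. The series in §4 is a relative form of Harvey's torsion-free derived series [Ha]. The use of planar covers in §5 is inspired by Casson and Gordon [CG].

## 2. Linking forms and depth

A group is *PTFA* if it has a finite normal series with torsion-free abelian quotients. We use the following standard facts about a PTFA group $\Gamma$; see [COT03, §2] and [Co].

* The ring $\mathbb Q\Gamma$ is an Ore domain, with skew field of fractions $\mathcal K_\Gamma$.
* For $N\trianglelefteq\Gamma$, one may invert $\mathbb QN\smallsetminus0$ in $\mathbb Q\Gamma$. The resulting ring $\mathcal R(\Gamma,N)\subset\mathcal K_\Gamma$ has any transversal of $N$ as a basis over $\mathcal K_N$. Note that $\mathcal R(\Gamma,1)=\mathbb Q\Gamma$.
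* If $Y$ is a connected finite complex with $b_1(Y)=1$, and $\pi_1Y\to\Gamma$ is nontrivial, then $H_0(Y;\mathcal K_\Gamma)=H_1(Y;\mathcal K_\Gamma)=0$. If $Y$ is $E(K)$ or $M(K)$, then all of $H_*(Y;\mathcal K_\Gamma)$ vanishes.

Modules are left modules. Let $Y$ be $E(K)$ or $M(K)$ as above, and let $\mathcal R=\mathcal R(\Gamma,N)$. Given 1-cycles $x,y$ over $\mathcal R$ with disjoint supports, choose a 2-chain $d$ over $\mathcal K_\Gamma$ with $\partial d=x$. The equivariant intersection number $\operatorname{lk}(x,y)=d\cdot y\in\mathcal K_\Gamma$ is independent of $d$. Modulo $\mathcal R$, it gives the Blanchfield form
$$B\ell\colon H_1(Y;\mathcal R)\times H_1(Y;\mathcal R)\to\mathcal K_\Gamma/\mathcal R,\qquad B\ell(ax,by)=a\,B\ell(x,y)\,\bar b .$$

Now let $G=\pi_1E(P(U))$, with commutator subgroup $G'$. Call $G_0\trianglelefteq G$ *admissible* if $G_0\subset G'$ and $G/G_0$ is PTFA. Let $B\ell_{G_0}$ be the Blanchfield form of $E(P(U))$ over $\mathcal R(G/G_0,G'/G_0)$. Elements of $G_0$ lift to cycles, so this form can be evaluated on them.

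An inclusion $G_0\supset G_1$ of admissible subgroups is an *isotropic step* if $B\ell_{G_0}(x,y)=0$ for all $x,y\in G_1$. Equality $G_0=G_1$ is allowed.

**Definition 2.1.** The *depth* of $P$ is the least $c$ for which there is no chain of isotropic steps
$$G'=G_0\supset G_1\supset\dots\supset G_c\quad\text{with}\quad\eta\in G_c .$$
It is infinite if there is no such $c$.

The form $B\ell_{G'}$ is the classical rational Blanchfield form. By Gauss's lemma, the integral and rational self-pairings of $\eta$ vanish together. So $B\ell(\eta,\eta)\neq0$ implies depth one. If $\Delta_{P(U)}=1$, constant chains show that the depth is infinite.

## 3. Four-manifolds and signatures

### Fillings

For a group $N$, let $N^{[1]}$ be generated by the images of $\mathcal G'$ under all homomorphisms $\mathcal G\to N$ from knot groups $\mathcal G$. Put $N^{[0]}=N$ and $N^{[k+1]}=(N^{[k]})^{[1]}$. This series is functorial, and each term is contained in the corresponding term of the derived series.

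An iterated satellite has nested knot exteriors $E_0\supset E_1\supset\cdots$. Since the winding numbers vanish, $\pi_1E_{k+1}$ maps into $(\pi_1E_k)'$. By induction,
$$\text{every homomorphism }\pi_1E_0\to N\text{ sends }\pi_1E_k\text{ into }N^{[k]}.\tag{1}$$

Fix $n\ge1$. A *filling of excess $g$* for a knot $X$ is a compact connected oriented 4-manifold $V$, with fundamental group $\pi$, such that:

* $\partial V=M(X)$, and $H_1(M(X))\to H_1(V)$ is an isomorphism;
* $b_2(V)=r+2g$, and there are $z_1,\dots,z_r\in H_2(V;\mathbb Z[\pi/\pi^{[n+1]}])$ with intersection numbers $\lambda(z_i,z_j)=\pm\delta_{ij}$.

**Lemma 3.1.** *If $D\in\mathcal D_{n+1}$ and $g_4(X+D)=g$, then $X$ has a filling of excess $g$.*

*Proof.* Represent $D$ by a sum of knots $\pm(Q_j(K_j)\#-Q_j(U))$, where each $Q_j$ is a composite of $n+1$ patterns. Take a genus $g$ surface in $D^4$ bounded by $X\#D$.

In each $E(K_j)\subset E(X\#D)$, choose crossing circles on which $\pm1$ surgery unknots $K_j$. Attach the corresponding 2-handles to $D^4$. The new boundary is $S^3$, and the new boundary knot is the sum of $X$ and a slice knot. Adding a concordance gives a genus $g$ surface $\Sigma$, bounded by $X$, in a simply connected 4-manifold $Z$.

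Let $Y_j$ be the union of a collar on $E(K_j)$ and its 2-handles. The $Y_j$ are disjoint and miss $\Sigma$. The crossing circles are null-homologous in $E(K_j)$. So the $Y_j$ carry a basis $z_1,\dots,z_r$ of $H_2(Z)$ with intersection numbers $\pm\delta_{ij}$.

It follows that $\Sigma$ is null-homologous relative to the boundary. Its exterior therefore has $H_1=\mathbb Z$, generated by a meridian, and has Euler characteristic $r+2g$. Frame $\Sigma$ so that push-offs of its curves are null-homologous in the exterior. Along $\Sigma\times S^1$, attach the product of a genus $g$ handlebody with $S^1$. The result $V$ has boundary $M(X)$, the required first homology, and $b_2(V)=\chi(V)=r+2g$.

By (1), $\pi_1Y_j$ maps into $\pi^{[n+1]}$. So the $Y_j$ lift homeomorphically to the associated cover, and the $z_i$ lift with the same intersection numbers. ∎

A *coefficient quotient* of a filling is a PTFA group $\Gamma=\pi/H$ with $\pi^{[n+1]}\subset H\subset\pi'$. Write $M=M(X)$. The Cheeger–Gromov invariant $\rho(M,\Gamma)$ is the $L^2$-signature of $V$ minus its ordinary signature. The $L^2$-signature of a Hermitian form over $\mathcal K_\Gamma$ is additive, is bounded in absolute value by the rank, and equals $\pm1$ on $\langle\pm1\rangle$ [COT03, §5; Cha08].

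**Lemma 3.2.** *Let $\Gamma$ be a coefficient quotient of a filling of excess $g$, and let $\mathcal R=\mathcal R(\Gamma,N)$ for some $N\trianglelefteq\Gamma$.*

1. $|\rho(M,\Gamma)|\le4g$.
2. *If $x_1,\dots,x_q\in H_1(M;\mathcal R)$ vanish in $H_1(V;\mathcal R)$, then the matrix $(B\ell(x_i,x_j))$ is represented by a matrix over $\mathcal K_\Gamma$ of rank at most $2g$. In particular it vanishes if $g=0$.*

*Proof.* By §2 and duality, $H_*(V;\mathcal K_\Gamma)$ is concentrated in degree two. Its dimension is $\chi(V)=r+2g$. The $z_i$ split off the same diagonal form over $\mathcal K_\Gamma$ and over $\mathbb Q$, and in both cases the orthogonal complement has dimension $2g$. This proves part 1.

For part 2, choose 2-chains $c_i$ in $V$ over $\mathcal R$, and $d_i$ in $M$ over $\mathcal K_\Gamma$, both with boundary $x_i$. Since $c_i\cdot z_j\in\mathcal R$, we can add an $\mathcal R$-combination of the $z_j$ to $c_i$ so that all $c_i\cdot z_j=0$. The classes $\hat c_i=c_i-d_i$ then lie in the orthogonal complement, so their Gram matrix has rank at most $2g$.

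To compute $\lambda(\hat c_i,\hat c_j)$, use disjoint representatives of the two boundary cycles and push $\hat c_i$ into the interior. This gives $\lambda(\hat c_i,\hat c_j)=c_i\cdot c_j\pm d_i\cdot x_j$, with a universal sign. The first term lies in $\mathcal R$, and the second represents $\pm B\ell(x_i,x_j)$. ∎

### Sums of iterated satellites

From now on let
$$Q=P_1\circ\dots\circ P_n,\qquad X=\#_{i\in I}\,\epsilon_iQ(K_i),\qquad\epsilon_i=\pm1 .$$
The $i$th summand gives nested exteriors $E_{i,0}\supset\dots\supset E_{i,n}$ in $M$, where $E_{i,k}=\epsilon_iE(P_{k+1}\circ\dots\circ P_n(K_i))$. Exteriors with different $i$ are disjoint.

Given a filling, let $\Pi_{i,k}\subset\pi$ be the image of $\pi_1E_{i,k}$, and let $\mu_{i,k}\in\Pi_{i,k}$ be a meridian. Choose base paths compatibly, and orient each $\mu_{i,0}$ as a meridian of $X$. By (1),
$$\Pi_{i,k}\subset\pi^{[k]},\qquad \Pi_{i,k}'\subset\pi^{[k+1]} .$$

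Linking numbers over a coefficient quotient $\Gamma$ are local in the following two senses. Assume $\mu_{i,k}\ne1$ in $\Gamma$.

**(L1)** A cycle in $E_{i,k}$ bounds over $\mathcal K_\Gamma$ inside $E_{i,k}$. So it has linking number zero with cycles outside $E_{i,k}$, and its linking numbers with cycles inside can be computed in $E_{i,k}$.

**(L2)** For $k<n$, collapsing $E_{i,k+1}$ to a solid torus gives a map $E_{i,k}\to E(P_{k+1}(U))$. On fundamental groups it is the quotient by the normal closure of $(\pi_1E_{i,k+1})'$. It sends $\mu_{i,k+1}$ to the axis, up to conjugation and inversion. If $\Pi_{i,k+1}'$ dies in $\Gamma$, this map preserves linking numbers of cycles outside $E_{i,k+1}$, up to the sign $\epsilon_i$. To see this, push a bounding chain forward.

Put $L=7\cdot10^7(\operatorname{cr}Q(U)+1)$, where $\operatorname{cr}$ is the crossing number.

**Lemma 3.3.** *Let $\Gamma$ be a coefficient quotient of a filling of excess $g$ for $X$. Let $T=\{i:\mu_{i,n}=1\text{ in }\Gamma\}$. Then*
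$$\Big|\sum_{i\notin T}\epsilon_i\rho_0(K_i)\Big|\le L|I|+4g .$$

*Proof.* The knot $X$ is obtained from $X_0=\#_i\,\epsilon_iQ(U)$ by infection with the knots $\epsilon_iK_i$, and every $\Pi_{i,n}'$ dies in $\Gamma$. In this situation [CHL09, Lemma 2.3] gives
$$\rho(M(X),\Gamma)-\rho(M(X_0),\Gamma)=\sum_{i\notin T}\epsilon_i\rho_0(K_i).$$
By [Cha16], every Cheeger–Gromov invariant of $M(X_0)$ has absolute value at most $7\cdot10^7\operatorname{cr}(X_0)\le L|I|$. Now apply Lemma 3.2(1). ∎

In each of our theorems we will establish the following property, for a constant $\kappa\ge1$ depending only on $Q$.

> $(\ast_g)$ For every $S\subset I$ there is $T$ with $S\subset T\subset I$ such that
> $$|T|\le\kappa(g+|S|)\qquad\text{and}\qquad\Big|\sum_{i\notin T}\epsilon_i\rho_0(K_i)\Big|\le L|I|+4(g+|S|).$$

**Lemma 3.4.** *Let $C=\max(10L,45\kappa)$, and let $(J_j)$ be $C$-lacunary. Let $X=\#_{j\le l}\,a_jQ(J_j)$ with $a_l\neq0$, regarded as a sum of $\sum|a_j|$ summands. If $(\ast_g)$ holds for $X$, then $g>|a_l|/(4\kappa)$.*

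*Proof.* Put $w=4\kappa+1$ and $r_j=|\rho_0(J_j)|$. Then $C\ge9w$ and $r_j\geq 10L$. Choose $p$ maximizing $|a_p|w^p$, and put $a=|a_p|$. Then $|a_j|\le aw^{p-j}$ for all $j$, and in particular $a\ge|a_l|$.

Suppose $g\le a/(4\kappa)$. Let $S$ consist of the summands with $j>p$. Then $|S|\le a/(4\kappa)$, so $|T|\le a/2$. Also
$$\sum_{j<p}|a_j|r_j\le ar_p\sum_{k\ge1}9^{-k}=\frac{ar_p}8 .$$
At least $a/2$ summands with $j=p$ lie outside $T$, and they all have the same sign. So the left side of the signature inequality in $(\ast_g)$ is at least $\frac38ar_p$. The right side is at most
$$\frac1{10}\sum_{j\le p}|a_j|r_j+\frac{La}4+2a\le\Big(\frac9{80}+\frac1{40}+\frac1{10}\Big)ar_p<\frac38ar_p .$$
This is a contradiction. ∎

## 4. Proof of Theorem A

Let $V$ be a filling of excess zero for $X$. We construct quotients of $\pi$ that see increasingly much of one pattern while the group of its companion keeps cyclic image.

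A *pair* $(N,H)$ consists of normal subgroups of $\pi$ such that $\pi/N$ and $\pi/H$ are PTFA and
$$\pi^{[n]}\subset N\subset\pi',\qquad N^{[1]}\subset H\subset N .$$
Then $\Gamma=\pi/H$ is a coefficient quotient. Put $\bar N=N/H$ and $\mathcal R=\mathcal R(\Gamma,\bar N)$. For an $\mathcal R$-submodule $B\subset H_1(V;\mathcal R)$, define the *refinement*
$$H^+=\ker\big(H\to H/H'=H_1(V;\mathbb Z\Gamma)\to H_1(V;\mathcal R)/B\big).$$

**Lemma 4.1.** *$(N,H^+)$ is a pair.*

*Proof.* The subgroup $H^+$ is normal in $\pi$, and $H/H^+$ is torsion-free abelian. So $\pi/H^+$ is PTFA.

Let $\mathcal G\to N$ be a homomorphism from a knot group with meridian $\mu$ and Alexander polynomial $\Delta$. It sends $\mathcal G'$ into $H$. The resulting classes in $H/H'$ are annihilated by $\Delta(\mu)\in\mathbb Z\bar N$. This element has augmentation $\pm1$, so it is nonzero and hence invertible in $\mathcal R$. Thus $\mathcal G'$ maps into $H^+$, which proves $N^{[1]}\subset H^+$. ∎

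Suppose now that $k<n$, that $\pi^{[k+1]}\subset N$, and that $\mu_{i,k}\notin N$. Let $G=\pi_1E(P_{k+1}(U))$. Since $\Pi_{i,k+1}'\subset N^{[1]}\subset H^+$, (L2) gives a homomorphism $G\to\pi/H^+$.

The kernel of $G\to\pi/N$ is exactly $G'$, because $\Pi_{i,k}'\subset N$ and $\pi/N$ is torsion-free. Hence the kernels $G_H\supset G_{H^+}$ of the maps to $\pi/H$ and $\pi/H^+$ are admissible.

**Lemma 4.2.** *If the step $G_H\supset G_{H^+}$ is not isotropic, then $E_{i,k}$ contains cycles $x,y$ whose classes in $H_1(V;\mathcal R)$ lie in $B$, and for which $B\ell(x,y)\neq0$ in $\mathcal K_\Gamma/\mathcal R$.*

*Proof.* Let $\Lambda=G/G_H\subset\Gamma$ and $\mathcal R_0=\mathcal R(\Lambda,\Lambda')\subset\mathcal R$. There are $x,y\in G_{H^+}$ whose linking number $z\in\mathcal K_\Lambda$ is not in $\mathcal R_0$. Represent them by loops missing the axis. They then give loops in $E_{i,k}$ that lie in $H^+$, so their classes lie in $B$. By (L1) and (L2), it remains to show that $z\notin\mathcal R$.

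The ring $\mathcal R$ is a free left $\mathcal R_0$-module with a basis containing $1$. Indeed, take the products $\beta\gamma$, where $\beta$ runs over a left basis of $\mathcal K_{\bar N}$ over $\mathcal K_{\Lambda'}$, and $\gamma$ runs over lifts of right coset representatives of $\langle\mu_{i,k}\rangle$ in $\Gamma/\bar N$.

Write $az=b$ with $a,b\in\mathcal R_0$ and $a\ne0$. If $z$ were in $\mathcal R$, its coefficient $z_1$ at $1$ would satisfy $az_1=b$. Then $z=z_1\in\mathcal R_0$, a contradiction. ∎

**Lemma 4.3.** *Let $\mathbb K=\mathcal K_{\bar N}$. At most $2\dim_{\mathbb K}B$ of the exteriors $E_{i,0}$ contain cycles $x_i,y_i$ with classes in $B$ and $B\ell(x_i,y_i)\neq0$.*

*Proof.* Let $I_0$ be the set of such indices. Let $W_x$ and $W_y$ be the kernels of the maps $\mathbb K^{I_0}\to B$ defined by the $x_i$ and by the $y_i$. Each has codimension at most $\dim B$. By Lemma 3.2(2) and (L1),
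$$\sum_i a_i\,B\ell(x_i,y_i)\,\bar b_i=0\qquad\text{for all }a\in W_x,\ b\in W_y .$$

Order $I_0$. By row reduction, exactly $\dim W_x$ indices occur as the first nonzero position of a vector in $W_x$. Likewise, exactly $\dim W_y$ indices occur as the last nonzero position of a vector in $W_y$. These two sets are disjoint, since a common index would give a sum with exactly one nonzero term. So $2(|I_0|-\dim B)\le|I_0|$. ∎

**Proof of Theorem A.** Let $c$ be the largest depth of the $P_k$. Put $d=\deg\Delta_{P_1(U)}>0$ and $\kappa=2cd$. We show that $(\ast_0)$ holds for every $X$ with a filling of excess zero.

Fix $S\subset I$. We construct normal subgroups $\pi'=N_1\supset\dots\supset N_{n+1}$ with $N_k^{[1]}\subset N_{k+1}$, and hence with $\pi^{[k]}\subset N_k$. Given $N_{k+1}$, where $0\le k<n$, start with the pair $(N_{k+1},N_{k+1})$ and refine its second entry $c$ times. Call the resulting subgroup $N_{k+2}$. The submodules used in the refinements are as follows.

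* For $k\ge1$, always use $B=0$.
* For $k=0$, always use the submodule $B$ generated by the classes of $\Pi_{i,0}'$, for $i\in S$.

In the second case, these groups $\Pi_{i,0}'$ remain in $H$ after every refinement, so $B$ is defined at each stage. Moreover $\mathcal R$ is a skew Laurent ring $\mathbb K[\mu_{i,0}^{\pm1}]$. The submodule contributed by one index $i$ is a quotient of
$$\mathcal R\otimes_{\mathbb Q[t^{\pm1}]}H_1(E_{i,0};\mathbb Q[t^{\pm1}]),\qquad t=\mu_{i,0},$$
which has dimension $d$ over $\mathbb K$. Hence $\dim_{\mathbb K}B\le d|S|$.

Suppose that $\mu_{i,k}\notin N_{k+1}$ but $\mu_{i,k+1}\in N_{k+2}$. The $c$ refinements give a chain of admissible subgroups of $G=\pi_1E(P_{k+1}(U))$. It starts at $G'$, and its last term contains the axis. By the definition of depth, some step is not isotropic.

For $k\ge1$ this is impossible, by Lemmas 4.2 and 3.2(2). For $k=0$ we have $\mu_{i,0}\notin N_1$ for every $i$. So Lemmas 4.2 and 4.3 show that
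$$T=\{i:\mu_{i,1}\in N_2\}$$
has at most $2cd|S|$ elements. It contains $S$ by construction.

If $i\notin T$, induction on $k$ gives $\mu_{i,n}\notin N_{n+1}$. If $i\in T$, then $\Pi_{i,1}\subset N_2$, since a meridian normally generates a knot group. By (1), $\Pi_{i,n}\subset N_2^{[n-1]}\subset N_{n+1}$. Lemma 3.3, applied to $\pi/N_{n+1}$, now gives $(\ast_0)$.

Take $C=\max(10L,90cd)$. By Lemma 3.1, a nontrivial relation among the $Q(J_j)$ modulo $\mathcal D_{n+1}$ would give a filling of excess zero. This contradicts Lemma 3.4.

Finally, $\langle P^{n+1}(\mathcal C)\rangle\subset\mathcal D_{n+1}+\mathbb Z\,P^{n+1}(U)$. So the relations among the $P^n(J_j)$ in $\operatorname{gr}_n(P)$ form a cyclic group. If it is nonzero, delete one term occurring in its generator. This proves consequence 1. Consequence 2 follows because the multiples of $K$ contain a $C$-lacunary sequence. ∎

## 5. Proof of Theorem B

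Let $R=P(U)$ be fibered with fiber $F$. Put $G=\pi_1E(R)$, so that $G'=\pi_1F$. For $N\subset G'$ normal in $G$, let $F_N$ be the corresponding cover of $F$.

**Lemma 5.1.** *Let $N$ be admissible, and let $x,y\in H_1(F_N;\mathbb Q)$. Then $B\ell_N(x,y)=0$ if and only if the intersection numbers $x\cdot\gamma y$ in $F_N$ vanish for all $\gamma\in G/N$.*

*Proof.* The $G/N$-cover of $E(R)$ is $F_N\times\mathbb R$, and the coefficient ring is a skew Laurent ring $\mathbb K[t^{\pm1}]$. Its field of fractions embeds in both $\mathbb K((t))$ and $\mathbb K((t^{-1}))$. An element lies in $\mathbb K[t^{\pm1}]$ exactly when its two expansions agree as two-sided series.

Put $x$ at height $0$ and $y$ at height $\frac12$. Over each of the two series fields the chain complex is acyclic, so any chain bounding $x$ computes $\operatorname{lk}(x,y)$. Use the half-cylinders $x\times[0,\infty)$ and $x\times(-\infty,0]$, suitably oriented. The difference between the two expansions is then the equivariant intersection of $x\times\mathbb R$ with $y$. This equals $\pm\sum_\gamma(x\cdot\gamma y)\gamma$. ∎

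A *compression subgroup* is a normal subgroup of $G$ that is the normal closure in $\pi_1F$ of finitely many disjoint simple closed curves on $F$. The trivial subgroup is allowed.

We use Maskit's planarity theorem [Ma]: *the group of a regular planar cover of an oriented surface of finite type is the normal closure of powers of finitely many disjoint simple closed curves.*

**Lemma 5.2.** *Let $\mathcal X\subset G'$ be a subset. Suppose that for every $c$ there is a chain of isotropic steps $G_0^c\supset\dots\supset G_c^c$ with $\eta\in G_c^c$ and $G_0^c\cap\mathcal X=\emptyset$. Then some compression subgroup contains $\eta$ and misses $\mathcal X$.*

*Proof.* Since $G$ is countable, we can pass to a subsequence along which, for every $j$, the indicator function of $G_j^c$ converges pointwise. Call the limit subgroup $G_j$, and put $N=\bigcap_jG_j$. Then $N$ is normal in $G$, contains $\eta$, and misses $\mathcal X$. Also $G/N$ is torsion-free, since this property passes to pointwise limits and intersections.

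Represent $x,y\in N$ by transverse loops on $F$ with base paths. Each intersection point $p$ has a sign $\varepsilon_p$ and an element $g_p\in\pi_1F$. For any normal subgroup $N^*$ of $\pi_1F$ containing $x$ and $y$, the intersection number of their based lifts to $F_{N^*}$ is
$$\sum_{g_p\in N^*}\varepsilon_p .$$

Choose $j$ so that $G_j$ and $N$ contain the same elements $g_p$. Then choose $c>j$ in the subsequence so that $G_j^c$ also contains exactly these $g_p$, and so that $x,y\in G_{j+1}^c$. By Lemma 5.1 the sum vanishes for $N^*=G_j^c$. Hence it vanishes for $N^*=N$.

Thus the intersection form of $F_N$ is zero, so $F_N$ is planar. Apply Maskit's theorem to the interior of $F$. Since $G/N$ is torsion-free, the simple curves themselves lie in $N$. ∎

Taking $\mathcal X=\emptyset$ gives a criterion valid for every fibered knot: **if $\eta$ lies in no compression subgroup, then $P$ has finite depth.**

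Write $\gamma_k$ for the lower central series, so that $(G''/\gamma_3G')\otimes\mathbb Q=\wedge^2H_1(F;\mathbb Q)$. From now on let $\mathcal X$ be the set of elements of $G''$ whose class in this space is nonzero and fixed by the monodromy.

**Lemma 5.3.** *Suppose $R$ is anisotropic, and let $N\neq1$ be a compression subgroup. Then $N$ meets $\mathcal X$. If $\Delta_R$ is as in Theorem B(1), then $N$ is the normal closure of the longitude.*

*Proof.* The image of $N$ in $H_1(F;\mathbb Q)$ is a submodule spanned by disjoint curves. By Lemma 5.1, the Blanchfield form vanishes on it. So it is zero, and each defining curve bounds a subsurface of $F$. Discard the curves that bound discs. The outermost remaining curves bound disjoint subsurfaces $F_1,\dots,F_s$ of positive genus, with $s\ge1$.

Collapsing the curves shows that $G'/N$ is the free product of a free group and nontrivial closed surface groups $\pi_1\Sigma_1,\dots,\pi_1\Sigma_k$. Its abelianization is $H_1(F)$, and there
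$$\bigoplus_jH_1(\Sigma_j;\mathbb Q)=\bigoplus_jH_1(F_j;\mathbb Q)=:W .$$

By the Kurosh subgroup theorem, the monodromy permutes the conjugacy classes of the closed surface factors. It therefore permutes the $H_1(\Sigma_j;\mathbb Q)$ and preserves $W$. It also preserves the intersection form. Hence it fixes the nonzero element $\omega=\sum a_i\wedge b_i$ defined by a symplectic basis of $W$. The product of the oriented curves $\partial F_j$ lies in $N\cap G''$ and has class $\omega$. So $N$ meets $\mathcal X$.

If $\Delta_R$ is irreducible, then $W=H_1(F;\mathbb Q)$ and the permutation is transitive. The characteristic polynomial $\Delta_R$ of the monodromy is then a polynomial in $t^k$. Under the hypothesis of Theorem B(1), this forces $k=1$. Every remaining curve then bounds a subsurface of full genus, and so is parallel to $\partial F$. ∎

**Proof of Theorem B(1).** By Lemma 5.3, every compression subgroup dies in $\pi_1M(R)$. So none contains $\eta$, and the criterion above applies. ∎

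**Proof of Theorem B(2).** The one-curve case of [CFT, Theorem 1.5] states that infection of a slice knot by any knot, along an unknotted curve that is null-homotopic in a slice disc complement, gives a topologically slice knot. If $\eta=1$ in $G$, apply this to $R\#-R$. It shows that $P(K)$ is concordant to $R$ for every $K$.

Now suppose $\eta\ne1$. By Lemmas 5.2 and 5.3, there is $c$ such that
$$\text{no chain of isotropic steps }G_0\supset\dots\supset G_c\text{ has }\eta\in G_c\text{ and }G_0\cap\mathcal X=\emptyset.\tag{2}$$

Take $n=1$, $Q=P$ and $d=\deg\Delta_R$. Let $V$ be a filling of excess zero for $X$, and let $S\subset I$. We prove $(\ast_0)$ with $\kappa=2(c+1)d$. The first task is to find a starting pair in which $\mathcal X$ survives for most summands.

Let $D\trianglelefteq\pi$ be normally generated by $\pi^{[2]}$ and the groups $\Pi_{i,0}'$ for $i\in S$. Every knot group satisfies $[\mathcal G,\mathcal G']=\mathcal G'$, so $[\pi,D]=D$. By the five-term exact sequence, $H_2(V;\mathbb Q)\to H_2(\pi/D;\mathbb Q)$ is onto. This map is also zero, because the $z_j$ give a basis of $H_2(V;\mathbb Q)$ and lift to the $\pi/D$-cover. Thus $H_2(\pi/D;\mathbb Q)=0$.

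Put $\Theta=\pi'/D$ and $W=H_1(\Theta;\mathbb Q)$. By the Wang sequence, $t-1$ is surjective on $H_2(\Theta;\mathbb Q)$. We also have
$$W=H_1(V;\mathbb Q[t^{\pm1}])/B,$$
where $B$ is generated by the Alexander modules of the summands in $S$. So $W$ is finite-dimensional, and $\dim_{\mathbb Q}B\le d|S|$.

Consider the $t$-equivariant exact sequence
$$H_2(\Theta;\mathbb Q)\to\wedge^2W\to(\Theta'/\gamma_3\Theta)\otimes\mathbb Q\to0 .$$
On the image of the first map, $t-1$ is surjective, and hence injective by finite dimensionality. Therefore every nonzero $t$-invariant element of $\wedge^2W$ has nonzero image under the second map.

Let $H\subset\pi'$ be the preimage of the torsion subgroup of $\Theta/\gamma_3\Theta$. Then $\pi'/H$ is torsion-free nilpotent. Knot groups have cyclic image in nilpotent groups, so $(\pi',H)$ is a pair.

By (L2), each summand gives a homomorphism $G\to\pi/D$, and hence a map $H_1(F;\mathbb Q)\to W$. Apply Lemma 4.3 to the pair $(\pi',\pi')$. Since $R$ is anisotropic, this map is injective for all but at most $2d|S|$ summands. Whenever it is injective, the preceding paragraphs show that $G_H\cap\mathcal X=\emptyset$.

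Now refine $(\pi',H)$ $c$ times, using the submodules generated by the $\Pi_{i,0}'$ for $i\in S$, exactly as in §4. Call the resulting subgroup $N_2$, and put $T=\{i:\mu_{i,1}\in N_2\}$. Then $S\subset T$. By (2), an index in $T$ is either one of the exceptions above or has a non-isotropic step. Lemmas 4.2 and 4.3 give
$$|T|\le2d|S|+2cd|S|.$$

Lemma 3.3 now gives $(\ast_0)$. As at the end of §4, it follows that $\operatorname{gr}_1(P)$ has infinite rank. ∎

## 6. Proof of Theorem C

Let $Q=P^n$. Let $f\in\mathbb Q(t)$ represent $B\ell(\eta,\eta)$, and let $e\ge1$ be its pole order at $\zeta$. Since $\Delta_{P(U)}(1)\neq0$, we have $m\geq2$.

Let $V$ be a filling of excess $g$ for $X$. Write $\pi_r^{(k)}$ for the rational derived series: $\pi_r^{(0)}=\pi$, and $\pi_r^{(k+1)}$ is the kernel of $\pi_r^{(k)}\to H_1(\pi_r^{(k)};\mathbb Q)$. Put
$$\Gamma_k=\pi/\pi_r^{(k)},\qquad A_k=\pi_r^{(k)}/\pi_r^{(k+1)} .$$
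Then $A_k$ is torsion-free abelian, $A_k\otimes\mathbb Q=H_1(V;\mathbb Q\Gamma_k)$, and $\mu_{i,k}$ defines an element of $A_k$. The groups $\Gamma_1,\dots,\Gamma_{n+1}$ are coefficient quotients.

**Proposition 6.1.** *At most $(2m)^ng$ of the elements $\mu_{i,n}$ are trivial in $A_n$.*

As explained in [CMP], the difficulty in such estimates is counting generators of modules over noncommutative rings. We use a density instead.

Let $T$ be the set of indices in the proposition. Call $\Omega\subset\Gamma_k\times T$ a *level set* if there is a homomorphism $\theta\colon A_k\to\mathbb Q$ with
$$\theta(\gamma\mu_{i,k}\gamma^{-1})=1\quad\text{for all }(\gamma,i)\in\Omega .$$
Let $s_k$ be the largest real number such that, for every finite $F\subset\Gamma_k$, the set $F\times T$ contains a level set of size at least $s_k|F|$. Then $s_0=|T|$ and $s_n=0$.

**Lemma 6.2.** *For $0\le k<n$, we have $s_{k+1}\ge(s_k-2g)/(2m)$.*

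This proves the proposition, because it gives
$$0=s_n\ge(2m)^{-n}|T|-2g\sum_{j\ge1}(2m)^{-j}\ge(2m)^{-n}|T|-g .$$

*Proof of Lemma 6.2.* Write $\Gamma=\Gamma_{k+1}$, $A=A_k$ and $\bar\Gamma=\Gamma/A=\Gamma_k$. Let $\mu_i\in A$ be the class of $\mu_{i,k}$. Let $\eta_i\in H_1(M;\mathbb Q\Gamma)$ be the class of $\mu_{i,k+1}$.

Let $T'=\{i\in T:\mu_i\text{ is nontrivial}\}$. Every level set at stage $k$ lies in $\bar\Gamma\times T'$. Fix a nonempty finite set $F\subset\Gamma$. We must find a large level set in $F\times T'$.

**Step 1: the relations.** Consider the rational vector space of relations $\sum_{i\in T'}b_i\eta_i=0$ that hold in $H_1(V;\mathbb Q\Gamma)$, with each $b_i\in\mathbb Q\Gamma$ supported on $F$. Let $B$ be a matrix whose $q$ rows form a basis of this space.

For $i\in T'$, the group $\Pi_{i,k}$ has infinite cyclic image $\langle\mu_i\rangle$ in $\Gamma$. By (L1) and (L2), the Blanchfield matrix of the $\eta_i$ is represented by $\Lambda=\operatorname{diag}(\epsilon_if(\mu_i))$. Lemma 3.2(2) gives
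$$B\Lambda B^*=Z+Y,\tag{3}$$
where $Z$ has entries in $\mathbb Q\Gamma$ and $Y$ has rank at most $2g$ over $\mathcal K_\Gamma$. Equation (3) shows that $Y$ has entries in $\mathcal S=\mathcal R(\Gamma,A)$.

**Step 2: finite matrices.** Choose a lift $\hat\gamma\in\Gamma$ of each $\gamma\in\bar\Gamma$. These lifts form a left basis of $\mathcal S$ over the commutative field $\mathcal K_A$.

The group $\bar\Gamma$ is solvable, hence amenable. Let $F_0$ run through a right Følner sequence in $\bar\Gamma$. Below, $o(1)$ refers to this sequence, with $F$, $B$ and $Y$ fixed. Let $\bar F$ be the image of $F$ in $\bar\Gamma$, and put
$$F_1=F_0\bar F^{-1},\qquad F_2=F_1\bar F\supset F_0 .$$
These are also right Følner sequences, of size $(1+o(1))|F_0|$.

For a matrix $\Xi$ over $\mathcal S$, let $\Xi_{ab}$ be the finite matrix over $\mathcal K_A$ of the following map: take a row vector supported on $F_a$, multiply it on the right by $\Xi$, and discard the coordinates outside $F_b$. No coordinates are discarded in $B_{12}$ or $\Lambda_{22}$. Hence (3) gives
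$$B_{12}\,\Lambda_{22}\,(B^*)_{21}=Z_{11}+Y_{11}.\tag{4}$$

The matrix $\Lambda_{22}$ is diagonal, with entries $\epsilon_if(\gamma\mu_i\gamma^{-1})$ indexed by $(\gamma,i)\in F_2\times T'$. The matrix $(B^*)_{21}$ is the conjugate transpose of $B_{12}$. Indeed, for $u\in\Gamma$ and $a\in A$, the equation $\hat\delta u=a\hat\gamma$ is equivalent to $\hat\gamma u^{-1}=a^{-1}\hat\delta$.

We claim that
$$\operatorname{rank}Y_{11}\le(2g+o(1))|F_0|.\tag{5}$$
This is clear if $q\le2g$. Otherwise, clearing denominators gives a $(q-2g)\times q$ matrix $\Xi$ over $\mathbb Q\Gamma$ with rows independent over $\mathcal K_\Gamma$ and $\Xi Y=0$. Let $F_1^-$ consist of those $\delta\in F_1$ whose right translates by the image of the support of $\Xi$ remain in $F_1$. Then $|F_1^-|=(1-o(1))|F_1|$. Multiplication by $\Xi$ embeds the vectors supported on $F_1^-$ in the kernel of $Y_{11}$. So the rank is at most $q|F_1|-(q-2g)|F_1^-|$, which proves (5).

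**Step 3: the leading pole.** Choose a level set $\Omega\subset F_0\times T'$ with $|\Omega|\ge s_k|F_0|$. Let $\theta\colon A\to\mathbb Q$ be the associated homomorphism.

Let $\mathbb U$ be the group of roots of unity whose orders divide a power of $m$. It is divisible, so there is a homomorphism $\mathbb Q\to\mathbb U$ sending $1$ to $\zeta$. Let $\chi\colon A\to\mathbb U$ be its composite with $\theta$.

Since $A$ is countable and torsion-free, there is an injective homomorphism $\psi\colon A\to\mathbb R$. Exponentials with distinct frequencies are linearly independent. So the rule
$$a\longmapsto\chi(a)\exp(h\psi(a))$$
embeds $\mathbb QA$ in $\mathbb C[[h]]$, and hence embeds $\mathcal K_A$ in $\mathbb C((h))$.

Since $\psi(\gamma\mu_i\gamma^{-1})\ne0$, the pole order at $h=0$ of the $(\gamma,i)$ entry of $\Lambda_{22}$ equals the pole order of $f$ at $\chi(\gamma\mu_i\gamma^{-1})$. By the choice of $\zeta$, this is at most $e$, with equality on $\Omega$.

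Multiply (4) by $h^e$ and set $h=0$. The term involving $Z$ disappears, and rank cannot increase under this specialization. We obtain complex matrices with
$$\operatorname{rank}(\mathbf B\mathbf D\mathbf B^\dagger)\le(2g+o(1))|F_0| .$$
Here $\mathbf B=\chi(B_{12})$, the dagger denotes conjugate transpose, and $\mathbf D$ is diagonal with support $\Omega'\supset\Omega$.

Let $\mathbf B'$ consist of the columns of $\mathbf B$ indexed by $\Omega'$. Sylvester's inequality gives
$$2\operatorname{rank}\mathbf B'-|\Omega'|\le(2g+o(1))|F_0| .$$
So the space of column vectors annihilated by $\mathbf B'$ has dimension at least $\frac12(s_k-2g-o(1))|F_0|$.

A subspace of dimension $v$ in a coordinate space contains a vector with at least $v$ coordinates equal to $1$. Also $|F_2\smallsetminus F_0|=o(|F_0|)$. Hence there is a column vector $\xi\colon F_2\times T'\to\mathbb C$ such that $\mathbf B\xi=0$ and
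$$\#\{(\gamma,i)\in F_0\times T':\xi(\gamma,i)=1\}\ge\tfrac12(s_k-2g-o(1))|F_0|.\tag{6}$$

**Step 4: returning to $F$.** Extend $\xi$ to the preimage of $F_2$ in $\Gamma$ by setting $\xi(a\hat\gamma,i)=\chi(a)\xi(\gamma,i)$. For $\delta\in F_1$, define a function on $F\times T'$ by
$$\xi_\delta(u,i)=\xi(\hat\delta u,i).$$
The equation $\mathbf B\xi=0$ says that each $\xi_\delta$ satisfies all rational linear relations among the vectors
$$u\eta_i\in H_1(V;\mathbb Q\Gamma),\qquad(u,i)\in F\times T'.$$

For each $u\in F$ and $\gamma\in F_0$, exactly one $\delta\in F_1$ has $\delta\bar u=\gamma$. If $\xi(\gamma,i)=1$, then $\xi_\delta(u,i)\in\mathbb U$ for this $\delta$. Average over $\delta$ and use (6). We find that some $\xi_\delta$ takes values in $\mathbb U$ on at least $\frac12(s_k-2g-o(1))|F|$ points.

Elements of $\mathbb U$ in distinct cosets of $\langle\zeta\rangle$ are linearly independent over $\mathbb Q$. Indeed, the field of $m^j$th roots of unity has degree $m^{j-1}$ over $\mathbb Q(\zeta)$. It is spanned over $\mathbb Q(\zeta)$ by any representatives of the $m^{j-1}$ cosets of such roots, so these representatives form a basis.

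In each coset, choose a value that $\xi_\delta$ takes most often. There is a $\mathbb Q$-linear map $\tau\colon\mathbb C\to\mathbb Q$ sending all the chosen values to $1$. Each coset has $m$ elements, so $\tau\xi_\delta=1$ on at least
$$\frac1{2m}(s_k-2g-o(1))|F|$$
points.

The function $\tau\xi_\delta$ still satisfies all rational relations among the $u\eta_i$. It is therefore given by a linear functional on $H_1(V;\mathbb Q\Gamma)=A_{k+1}\otimes\mathbb Q$. The points where it equals $1$ form a level set in $F\times T'$. Passing to the limit along the Følner sequence proves the lemma. ∎

**Proof of Theorem C.** Let $X=\#_j\,a_jP^n(J_j)$ and $g=g_4(X+D)$. By Lemma 3.1, $X$ has a filling $V$ of excess $g$.

Given $S\subset I$, perform surgery on push-ins of the circles $\mu_{i,n}$ for $i\in S$. These circles are null-homologous, so $H_1$ is unchanged and $b_2$ increases by $2|S|$. The classes $z_j$ can be represented away from the circles. They persist with the same intersection numbers, by functoriality of $\pi^{[n+1]}$. We obtain a filling of excess $g+|S|$ in which $\mu_{i,n}=1$ for all $i\in S$.

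Apply Proposition 6.1 to this filling, and apply Lemma 3.3 to its quotient $\Gamma_{n+1}$. This gives $(\ast_g)$ with $\kappa=(2m)^n$. Lemma 3.4 now proves the theorem, with $C=\max(10L,45(2m)^n)$. ∎

## References

* [CG] A. Casson, C. Gordon, *A loop theorem for duality spaces and fibred ribbon knots*, Invent. Math. 74 (1983).
* [Cha08] J. C. Cha, *Topological minimal genus and $L^2$-signatures*, Algebr. Geom. Topol. 8 (2008).
* [Cha14] J. C. Cha, *Amenable $L^2$-theoretic methods and knot concordance*, Int. Math. Res. Not. (2014).
* [Cha16] J. C. Cha, *A topological approach to Cheeger–Gromov universal bounds for von Neumann $\rho$-invariants*, Comm. Pure Appl. Math. 69 (2016).
* [CK] J. C. Cha, T. Kim, *Iterated satellite operators on the knot concordance group*, arXiv:2402.04629.
* [CMP] J. C. Cha, A. N. Miller, M. Powell, *Two-solvable and two-bipolar knots with large four-genera*, arXiv:1901.02060.
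* [Co] T. Cochran, *Noncommutative knot theory*, Algebr. Geom. Topol. 4 (2004).
* [CFT] T. Cochran, S. Friedl, P. Teichner, *New constructions of slice links*, Comment. Math. Helv. 84 (2009).
* [CHL09] T. Cochran, S. Harvey, C. Leidy, *Knot concordance and higher-order Blanchfield duality*, Geom. Topol. 13 (2009).
* [CHL11] T. Cochran, S. Harvey, C. Leidy, *Primary decomposition and the fractal nature of knot concordance*, Math. Ann. 351 (2011).
* [CoK] T. Cochran, T. Kim, *Higher-order Alexander invariants and filtrations of the knot concordance group*, Trans. Amer. Math. Soc. 360 (2008).
* [COT03] T. Cochran, K. Orr, P. Teichner, *Knot concordance, Whitney towers and $L^2$-signatures*, Ann. of Math. 157 (2003).
* [COT04] T. Cochran, K. Orr, P. Teichner, *Structure in the classical knot concordance group*, Comment. Math. Helv. 79 (2004).
* [CT] T. Cochran, P. Teichner, *Knot concordance and von Neumann $\rho$-invariants*, Duke Math. J. 137 (2007).
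* [DHMS] I. Dai, M. Hedden, A. Mallick, M. Stoffregen, *Rank-expanding satellites, Whitehead doubles, and Heegaard Floer homology*, arXiv:2209.07512.
* [Gi] P. Gilmer, *On the slice genus of knots*, Invent. Math. 66 (1982).
* [Ha] S. Harvey, *Homology cobordism invariants and the Cochran–Orr–Teichner filtration of the link concordance group*, Geom. Topol. 12 (2008).
* [HPC] M. Hedden, J. Pinzón-Caicedo, *Satellites of infinite rank in the smooth concordance group*, Invent. Math. 225 (2021).
* [Li] C. Livingston, *Rank-expanding satellite operators on the topological knot concordance group*, Michigan Math. J. (2025); arXiv:2211.04272.
* [Ma] B. Maskit, *A theorem on planar covering surfaces with applications to 3-manifolds*, Ann. of Math. 81 (1965). See also *Kleinian Groups*, Springer, 1988, §X.A.
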